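\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[theorem]{Example}

\newcommand{\B}{{\mathbb B}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\V}{{\mathbb V}}
\newcommand{\sD}{{\mathcal D}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\db}{\overline{\partial}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}

\title[Milnor--Wood and Arakelov inequalities]{$L^2$--Cohomology and the inequalities of Milnor--Wood and Arakelov on compact K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

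\begin{document}

\begin{abstract}
Let $X$ be a compact K\"ahler manifold of dimension $n$ and $\rho$ a representation of $\pi_1(X)$ in the connected automorphism group of a bounded symmetric domain of dimension $n$. We prove that the normalized volume of $\rho$, if it is not zero, satisfies
$$
|\vol(\rho)| \le \chi(X,K_X),
$$
and that equality forces $X$ to be bimeromorphic to a smooth quotient of the domain. For curves this is the Milnor--Wood inequality. We obtain in the same way a sharp Arakelov inequality for the top self--intersection of the Hodge bundle in weight one, whose equality case characterizes ball quotients, and a version in arbitrary weight. No positivity or minimality is assumed for $X$.
\end{abstract}

\maketitle

\section*{Introduction}

Milnor~\cite{milnor} and Wood~\cite{wood} showed that
$$
|e(\rho)| \le 2g-2
$$
for the Euler number of a representation $\rho:\pi_1(X)\to PU(1,1)$, where $X$ is a compact curve of genus $g\ge 2$. By Goldman~\cite{goldman}, equality holds exactly for the Fuchsian representations. The counterpart in Hodge theory is the Arakelov inequality of Faltings and Deligne \cite{faltings,deligne}: a variation of Hodge structure (VHS) of weight one on $X$ has $\deg E^{1,0}\le r(g-1)$, where $r$ is the rank of the Higgs field.

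Both bounds depend on the base only through $g-1=\chi(X,K_X)$. The problem we address is whether they remain true in this form on a compact K\"ahler manifold of any dimension, and whether equality still characterizes locally symmetric spaces. We answer both questions positively.

The known extensions to higher dimension are of two kinds. In the first, the base itself is assumed to be locally symmetric or negatively curved; see Corlette~\cite{corlette}, Besson--Courtois--Gallot~\cite{bcg} and Bucher--Gelander~\cite{bg}. In the second, the bound is the self--intersection of the canonical class. This is the case for the Arakelov inequalities of Viehweg--Zuo and M\"oller--Viehweg--Zuo \cite{vz,mvz} (see also \cite{cgt}), for the Milnor--Wood inequality of Koziarz--Maubon~\cite{km} and for Kikuta's bound on the Carath\'eodory volume~\cite{kikuta}. Concerning $\chi(X,K_X)$, the work of Gromov~\cite{gromov} and Eyssidieux~\cite{eyssidieux} determines its sign in such situations, but does not compare it with the volume.

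\medskip
Throughout, $X$ is a connected compact K\"ahler manifold of dimension $n\ge1$, with universal covering $\tX$ and fundamental group $\Gamma$. We write $\chi(K_X)=(-1)^n\chi(\sO_X)$ for $\chi(X,K_X)$. This number is a bimeromorphic invariant, and it is at most the sum of the Betti numbers of $X$.

Let $\sD$ be a bounded symmetric domain of dimension $n$, possibly reducible, and $G={\rm Aut}(\sD)^0$. By a \emph{smooth compact quotient} of $\sD$ we mean $Y=\Lambda\backslash\sD$ for a torsion--free cocompact lattice $\Lambda\subset G$. The Bergman kernel of $\sD$ defines an invariant volume form $\beta_\sD$, and $\int_Y\beta_\sD=\chi(K_Y)$ for every such $Y$. The \emph{volume} of a representation $\rho:\Gamma\to G$ is the characteristic number
$$
\vol(\rho)=\int_X f^*\beta_\sD,
$$
where $f:\tX\to\sD$ is any smooth $\rho$--equivariant map. For $n=1$ one has $|\vol(\rho)|=|e(\rho)|/2$. Our first result is:

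\begin{theorem}\label{thmA}
If $\rho:\Gamma\to G$ has non--zero volume, then
$$
|\vol(\rho)|\le\chi(K_X).
$$
If equality holds, there is a bimeromorphic morphism from $X$ onto a smooth compact quotient of $\sD$. When no factor of $\sD$ is a disc, equality holds if and only if $\rho$ is induced by such a morphism, up to an automorphism of $G$.
\end{theorem}

The representation need not be discrete or underlie a VHS. The bound is independent of the one given by the canonical volume, and it can be smaller by an arbitrarily large factor (Example~\ref{exEL}).

Next let $\V$ be a polarized complex VHS on $X$ with Higgs bundle $(E=\bigoplus E^{p,q},\theta)$. For a tangent vector $\xi$ we denote by $\theta_\xi$ the corresponding endomorphism of the fibre of $E$. We say that $\V$ has \emph{maximal variation} if $\xi\mapsto\theta_\xi$ is injective at some point. Otherwise the left hand sides in the next two theorems are zero.

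\begin{theorem}\label{thmB}
Let $\V$ be of weight one and of maximal variation, and let $r$ be the maximal rank of the maps $\theta_\xi:E^{1,0}\to E^{0,1}$. Then
$$
c_1(E^{1,0})^n\le r^n\,\chi(K_X).
$$
Equality holds if and only if there is a bimeromorphic morphism from $X$ onto a smooth compact quotient of the ball $\B_n$ such that the period map is the composition of $\tX\to\B_n$ with a totally geodesic holomorphic embedding.
\end{theorem}

\begin{theorem}\label{thmC}
Let $\V$ be of maximal variation, with Hodge types $(p,w-p)$ for $0\le p\le w$. There is a constant $C_w$, depending only on $w$, such that
$$
\Bigl(\sum_p p\,c_1(E^{p,w-p})\Bigr)^n\le (C_w\rk\V)^n\,\chi(K_X).
$$
\end{theorem}

In particular the volume of a period map of given rank and weight is bounded by the Betti numbers of the base. The case $r=1$ of Theorem~\ref{thmB} leads to a proportionality inequality for subvarieties with arbitrary singularities:

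\begin{theorem}\label{thmD}
Let $Y$ be a quotient of $\B_m$ by a torsion--free discrete group, $Z\subset Y$ an irreducible compact subvariety of dimension $n\ge1$, and $X$ a projective desingularization of $Z$. Then
$$
K_Y^n\cdot Z\le (m+1)^n\,\chi(K_X),
$$
with equality if and only if $Z$ is the image of a totally geodesic subball.
\end{theorem}

Akdenizli and Memariansorkhabi~\cite{am} recently proved an inequality of this shape with the signed Euler characteristic of the intersection cohomology of $Z$ in place of $\chi(K_X)$. On totally geodesic subvarieties that quantity equals $(n+1)\chi(K_X)$.

\medskip
In section~\ref{L2} we express $\chi(K_X)$ as the integral of the Bergman kernel of $\tX$, following Atiyah~\cite{atiyah} and Gromov~\cite{gromov}. We then bound this kernel from below at each point. For pseudoconvex domains in $\C^n$ that bound is due to B{\l}ocki~\cite{blocki}, see also \cite{bz,bl}. We need it on complete K\"ahler manifolds, and prove it there with B{\l}ocki's tensor power trick. Theorem~\ref{thmA} is proved in section~\ref{volume}, Theorems~\ref{thmB} and \ref{thmD} in section~\ref{weightone}. In higher weight the period domain need not have non--constant holomorphic functions, and in section~\ref{higher} we replace them by Hodge norms of flat sections.

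We treat only compact bases, and the constant $C_w$ is not optimal.

\section{The $L^2$--cohomology of the universal covering}\label{L2}

For an $(n,0)$--form $s$ on a complex manifold $M$ of dimension $n$ put $|s|^2=2^{-n}i^{n^2}s\wedge\overline{s}$ and $\|s\|^2=\int_M|s|^2$. If $dz=dz_1\wedge\dots\wedge dz_n$, then $|dz|^2$ is the Lebesgue measure. Let $A^2(M)$ be the Hilbert space of holomorphic $n$--forms of finite norm, and $(s_j)$ an orthonormal basis. The \emph{Bergman form} is
$$
\beta_M=\sum_j|s_j|^2=\sup_{\|s\|\le1}|s|^2 .
$$
It is smooth and invariant under automorphisms, and $\beta_{M\times M'}$ is the product of $\beta_M$ and $\beta_{M'}$. If $M\subset\C^n$ is the unit ball of a norm, then $\beta_M(0)=|dz|^2/\vol(M)$.

\subsection{The holomorphic Euler characteristic as an $L^2$--index}

We fix a K\"ahler form $\kappa$ on $X$. Its pullback to $\tX$ is complete.

\begin{prop}\label{index}
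Assume that $\tX$ carries a smooth plurisubharmonic function $\psi$ which is strictly plurisubharmonic at some point and has bounded differential. Then
$$
\chi(K_X)=\int_X\beta_{\tX}.
$$
\end{prop}

\begin{proof}
Let $\sH^{p,q}$ be the space of harmonic $L^2$--forms of type $(p,q)$ on $\tX$. Atiyah's index theorem \cite{atiyah} states that
$$
\chi(K_X)=\sum_q(-1)^q\dim_\Gamma\sH^{n,q},
$$
and $\dim_\Gamma\sH^{n,0}=\int_X\beta_{\tX}$ by definition. The Hodge star identifies $\sH^{n,q}$ with $\sH^{n-q,0}$. So it is enough to show that $\sH^{k,0}=0$ for $k<n$.

A form $u\in\sH^{k,0}$ is closed and holomorphic, since the metric is complete. Hence $T=i^{k^2}u\wedge\overline{u}\wedge\kappa^{n-k-1}$ is closed, positive and integrable. Choose compactly supported functions $0\le h_j\le1$ which tend to $1$ and satisfy $\sup|dh_j|\to0$. Then
$$
\int h_j\,dd^c\psi\wedge T=-\int dh_j\wedge d^c\psi\wedge T\longrightarrow0 .
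$$
Thus the non--negative form $dd^c\psi\wedge T$ vanishes. Therefore $u=0$ on the open set where $\psi$ is strictly plurisubharmonic, and so everywhere.
\end{proof}

The assumption holds whenever there is an equivariant holomorphic map $f$ from $\tX$ to a bounded symmetric domain which is immersive at some point. Indeed, the Bergman metric has non--positive curvature, so $(1+{\rm dist}(0,\cdot)^2)^{1/2}$ is smooth and has positive definite Hessian and bounded gradient. Its pullback by $f$ is a function $\psi$ as required, because $df$ is bounded by equivariance.

\subsection{A lower bound for the Bergman form}

We use the following case of the $L^2$--existence theorem \cite[Th\'eor\`eme 4.1]{demailly}. Let $M$ be a complete K\"ahler manifold and $\varphi$ a smooth plurisubharmonic function. Let $\alpha=\overline{\eta}\wedge\sigma$ be a smooth, compactly supported, $\db$--closed form, with $\sigma$ of type $(\dim M,0)$ and $\eta$ of type $(1,0)$. If $i\eta\wedge\overline{\eta}\le H\,i\partial\db\varphi$ for a constant $H$, then there is a form $u$ with
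\begin{equation}\label{hormander}
\db u=\alpha,\qquad \int_M|u|^2e^{-\varphi}\le H\int_{{\rm supp}\,\alpha}|\sigma|^2e^{-\varphi}.
\end{equation}

In the next two statements $M$ is a complete K\"ahler manifold of dimension $n$, $z$ is a chart centred at $x\in M$, and $U$ is an open neighbourhood of $x$ which is relatively compact in the chart. We denote by $\vol(U)$ its Lebesgue measure.

\begin{lemma}\label{bergman}
Let $v:M\to[0,1]$ be smooth, with $\log v$ plurisubharmonic and $v=O(|z|^{2k})$ near $x$, where $k\ge1$. If $v\ge\varepsilon^{2k}$ on $\partial U$ for some $\varepsilon>0$, then
\begin{equation}\label{lower}
\beta_M(x)\ge\frac{\varepsilon^{2n}}{\vol(U)}\,|dz|^2 .
\end{equation}
\end{lemma}

\begin{proof}
We prove a rough estimate on the product $M^l$ and let $l$ tend to infinity. Constants $C$ do not depend on $l$. Put
$$
V(y_1,\dots,y_l)=\frac1l\sum_j v(y_j)^l,\qquad \tau=\frac{\varepsilon^{2kl}}{l},\qquad a=\frac nk .
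$$
Then $\log V$ is plurisubharmonic, $V\le1$, $\tau\le 1$, and $V\ge\tau$ on the boundary of $U^l$. Fix a smooth function $h:\R\to[0,1]$ which is $1$ on $(-\infty,1/3]$ and $0$ on $[2/3,\infty)$. Let $\sigma$ be the product of the forms $dz$ on $U^l$. The form $s_0=h(V/\tau)\sigma$ on $U^l$ has compact support, and we extend it by zero.

For $0<\delta\le1$ consider the smooth plurisubharmonic weight
$$
\varphi_\delta=a\log(V+\delta)+\frac1l\log(V+\tau).
$$
Since $V\,i\partial\db V\ge i\partial V\wedge\db V$, on the set $0<V\le\tau$ we have
$$
i\partial\db\varphi_\delta\ \ge\ \frac{\tau}{lV(V+\tau)^2}\,i\partial V\wedge\db V\ \ge\ \frac{1}{4l\tau^2}\,i\partial V\wedge\db V .
$$
So \eqref{hormander} applies to $\alpha=\db s_0$ with $H=4l\sup|h'|^2$. On the support of $\alpha$ one has
$$
e^{-\varphi_\delta}\le(\tau/3)^{-a}\tau^{-1/l}\le C\,l^a\varepsilon^{-2nl}.
$$
The weights $e^{-\varphi_\delta}$ increase as $\delta$ decreases. Taking a weak limit of the solutions for $\delta\to0$, we find $u$ with $\db u=\db s_0$ and
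$$
\int_{M^l}|u|^2\,V^{-a}(V+\tau)^{-1/l}\le C\,l^{a+1}\varepsilon^{-2nl}\vol(U)^l .
$$
Near $(x,\dots,x)$ the form $u$ is holomorphic, and $V^{-a}$ is at least a positive multiple of $|z|^{-2nl}$, which is not integrable on $\C^{nl}$. Hence $u$ vanishes at this point. Moreover $V^{-a}(V+\tau)^{-1/l}\ge1/2$ everywhere. Thus $s=s_0-u$ is holomorphic, agrees with $\sigma$ at $(x,\dots,x)$, and satisfies
$$
\|s\|^2\le C\,l^{a+1}\varepsilon^{-2nl}\vol(U)^l .
$$
If $\beta_M(x)=b\,|dz|^2$, the product formula gives $b^l\ge\|s\|^{-2}$. Now take $l$--th roots and let $l\to\infty$.
\end{proof}

\begin{cor}\label{bounded}
Let $f$ be a holomorphic map from $M$ to the unit ball of a finite--dimensional normed space, with $f(x)=0$ and $\|f\|\ge\varepsilon>0$ on $\partial U$. Then \eqref{lower} holds.
\end{cor}

\begin{proof}
Let $0<\varepsilon'<\varepsilon$. As $\partial U$ is compact, there are linear forms $\ell_1,\dots,\ell_d$ of norm one with $\max_j|\ell_j\circ f|\ge\varepsilon'$ on $\partial U$. Lemma~\ref{bergman} applies to $v=\frac1d\sum_j|\ell_j\circ f|^{2k}$, with $\varepsilon'd^{-1/(2k)}$ in place of $\varepsilon$. Let $k\to\infty$ and then $\varepsilon'\to\varepsilon$.
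\end{proof}

\section{The volume of a representation: Milnor--Wood inequalities}\label{volume}

In this section $\sD\subset\C^n$ is a bounded symmetric domain in its Harish-Chandra realization. It is then the unit ball of a norm.

\subsection{Equivariant holomorphic maps}

\begin{prop}\label{holomorphic}
Let $\rho:\Gamma\to G$, and let $f:\tX\to\sD$ be a $\rho$--equivariant holomorphic map which is immersive at some point. Then $\vol(\rho)\le\chi(K_X)$. Equality holds if and only if $\rho$ is an isomorphism onto a torsion--free cocompact lattice $\Lambda$ and $f$ induces a bimeromorphic morphism $X\to\Lambda\backslash\sD$.
\end{prop}

\begin{proof}
Let $\tX^\circ$ be the dense open set where $df$ is invertible, and $x\in\tX^\circ$. After composing with an automorphism we have $f(x)=0$. Use $z=f$ as a chart and take $U=\varepsilon\sD$ with $\varepsilon$ small. Corollary~\ref{bounded} gives $\beta_{\tX}(x)\ge|dz|^2/\vol(\sD)$. By continuity
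$$
\beta_{\tX}\ge f^*\beta_\sD
$$
on $\tX$, and the inequality follows from Proposition~\ref{index}.

Assume that equality holds. Then $\beta_{\tX}=f^*\beta_\sD$ everywhere. The pullback $f^*$ is injective on $A^2(\sD)$. Its image, with the norm coming from $\sD$, is a Hilbert space whose reproducing kernel is the pullback of the Bergman kernel of $\sD$. This kernel agrees with that of $A^2(\tX)$ on the diagonal. Both are holomorphic in one variable and antiholomorphic in the other, so they agree everywhere. A Hilbert space is determined by its reproducing kernel, and therefore $f^*:A^2(\sD)\to A^2(\tX)$ is an isometry.

Let $\nu(z)$ be the number of points in $f^{-1}(z)\cap\tX^\circ$. The change of variables formula yields
$$
\int_\sD P\overline{Q}\,\nu\,|dz|^2=\int_\sD P\overline{Q}\,|dz|^2
$$
for all holomorphic polynomials $P,Q$. In particular $\nu$ is integrable, and the Stone--Weierstrass theorem shows that $\nu=1$ almost everywhere. The set where $\nu\ge2$ is open, hence empty. So $f$ is injective on $\tX^\circ$ and has dense image.

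Take a non--empty open set $W\subset\tX^\circ$ whose $\Gamma$--translates are disjoint. Then the open sets $\rho(\gamma)f(W)$ are disjoint as well. Hence $\rho$ is injective and $\Lambda=\rho(\Gamma)$ is discrete. The induced map $X\to Y=\Lambda\backslash\sD$ has compact and dense image, so it is surjective and $Y$ is compact. It has degree one, so it is bimeromorphic.

The space $Y$ has quotient singularities. By \cite[Theorem 7.8]{kollar}, a resolution of such a space induces an isomorphism of fundamental groups. If $\rho(\gamma)$ has a fixed point in $\sD$, then $\gamma$ maps to the trivial element of $\pi_1(Y)$, and so $\gamma=1$. Thus $\Lambda$ acts freely, which means that it is torsion--free.

Conversely, for a bimeromorphic morphism onto a smooth compact quotient $Y$ we have $\vol(\rho)=\int_Y\beta_\sD=\chi(K_Y)=\chi(K_X)$.
\end{proof}

\subsection{Arbitrary representations}

We need three known results.
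\begin{itemize}
\item[(a)] A representation of $\Gamma$ which fixes no point of the visual boundary of a symmetric space of non--compact type admits an equivariant harmonic map $f$ \cite{corlette}.
\item[(b)] Such a map is pluriharmonic. More precisely, the Levi-Civita connection makes the pullback of the complexified tangent bundle holomorphic, and $\partial f$ is a holomorphic one--form with values in it. Suppose that the target is an irreducible bounded symmetric domain of dimension at least two and $f$ is a submersion at some point, or that the target is a ball and $df$ has real rank greater than two at some point. Then $f$ is holomorphic or antiholomorphic. This is the theory of Siu and Sampson, see \cite{siu,ct} and \cite[Chapter 6]{abckt}.
\item[(c)] A $\kappa$--stable system of Hodge bundles $E^{1,0}\oplus E^{0,1}$ of ranks $(1,1)$ with $c_1^2=4c_2$ in real cohomology comes from a representation in $PU(1,1)$ and an equivariant holomorphic map to the disc. The tangent bundle of the disc pulls back to ${\rm Hom}(E^{1,0},E^{0,1})$ \cite[Theorem 1, Proposition 3.4 and \S8]{simpson}.
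\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Suppose that $\rho$ fixes a boundary point. The gradient of the corresponding Busemann function is an invariant vector field of constant non--zero divergence. Then $\beta_\sD$ has a $\rho(\Gamma)$--invariant primitive and $\vol(\rho)=0$, contrary to the assumption. So by (a) there is an equivariant harmonic map $f$.

Write $\sD=\prod\sD_j$ with irreducible factors, and $\rho=(\rho_j)$, $f=(f_j)$. The volume of $\rho$ is the cup product of the classes $[f_j^*\beta_{\sD_j}]$. As it is non--zero, every $f_j$ is a submersion at some point. We may compose $f_j$ with an antiholomorphic isometry of $\sD_j$. This changes $\rho$ by an automorphism of $G$ and preserves $|\vol(\rho)|$. By (b) we can therefore assume that $f_j$ is holomorphic whenever $\dim\sD_j\ge2$.

Let $\sD_j$ be a disc, and let $L$ be the holomorphic line bundle on $X$ given by $f_j^*T_{\sD_j}$. Its Chern class $c_1(L)=-2[f_j^*\beta_{\sD_j}]$ is non--zero and has square zero. So $\deg_\kappa L\ne0$; for $n\ge2$ this is the Hodge index theorem. After a conjugation we have $\deg_\kappa L<0$. Then $f_j$ is not antiholomorphic, and $\partial f_j$ has a non--zero component $\theta\in H^0(X,\Omega^1_X\otimes L)$. The system of Hodge bundles
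$$
E^{1,0}=\sO_X,\qquad E^{0,1}=L,\qquad \theta:\sO_X\to L\otimes\Omega^1_X
$$
is stable, because $L$ is its only saturated $\theta$--invariant subsheaf of rank one. Also $c_1^2-4c_2=c_1(L)^2=0$. By (c) we can replace $(\rho_j,f_j)$ by a pair in which the map is holomorphic, without changing the class $[f_j^*\beta_{\sD_j}]$.

Now $f$ is holomorphic, and it is immersive at some point since the volume is non--zero. All assertions follow from Proposition~\ref{holomorphic}. For the last one, note that without disc factors we have changed $\rho$ only by an automorphism of $G$. Every such automorphism is induced by an isometry of $\sD$, so it preserves $|\vol(\rho)|$.
\end{proof}

One consequence is a Hurwitz inequality for the holomorphic Euler characteristic.

\begin{cor}
Let $Y$ be a smooth compact quotient of $\sD$ and $X\to Y$ a continuous map of degree $d\ne0$. Then $|d|\,\chi(K_Y)\le\chi(K_X)$.
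\end{cor}

\begin{proof}
The induced representation has volume $d\,\chi(K_Y)$.
\end{proof}

\begin{ex}\label{exEL}
For $f$ as in Proposition~\ref{holomorphic}, the nef line bundle $f^*K_\sD$ injects into $K_X$. This gives the elementary bound $\vol(\rho)\le\vol(K_X)/c$, where $c$ is the anticanonical degree of the compact dual of $\sD$. For $\sD=\B_2$ it implies our inequality, by Miyaoka--Yau. The following variant of a construction of Ein and Lazarsfeld~\cite{el} shows that in general it does not.

Let $C$ be a curve of genus $e+1\ge2$ and $C'\to C$ a double covering with $2b>0$ branch points. Let $X$ be a resolution of the quotient of $(C')^3$ by the diagonal involution. This quotient has terminal singularities, and the two eigenspaces of the cohomology of $K_{C'}$ have Euler characteristics $e$ and $e+b$. For the tridisc $c=48$, and we get
$$
\chi(K_X)=e^3+3e(e+b)^2,\qquad \frac{\vol(K_X)}{48}=\frac{(2e+b)^3}{2}=\chi(K_X)+\frac{b^3}{2}.
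$$
The map $X\to C^3$ gives a representation of non--zero volume, and the ratio of the two bounds tends to infinity with $b$.
\end{ex}

\section{Higgs bundles of weight one: Arakelov inequalities and ball quotients}\label{weightone}

Let $\V$ be a VHS of any weight. In local coordinates write $\theta=\sum\theta_j\,dz_j$ and put
$$
\lambda=\frac{i}{2\pi}\sum_{j,k}\tr(\theta_j\theta_k^*)\,dz_j\wedge d\overline{z}_k ,
$$
with adjoints taken for the Hodge metric. By Griffiths' curvature formula, $\lambda$ represents $\sum_p p\,c_1(E^{p,q})$. If the $\theta_j$ are orthonormal at $x$ for the Hilbert--Schmidt product, then
\begin{equation}\label{lambda}
\lambda^n(x)=\frac{n!}{\pi^n}\,|dz|^2=\frac{|dz|^2}{\vol(\B_n)} .
\end{equation}

For a matrix $z$ we denote by $\|z\|$, $|z|$ and $\|z\|_1$ the operator norm, the Hilbert--Schmidt norm and the trace norm. In weight one, with Hodge numbers $a$ and $b$, the period map $f$ takes values in
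$$
\sD_{a,b}=\{z\in{\rm Hom}(\C^a,\C^b):\|z\|<1\}.
$$
The matrix $df(\xi)$ has the same rank as $\theta_\xi$, and the two agree when $f(x)=0$. The form $\lambda$ is the pullback of the invariant form whose value at the origin is $\frac{i}{2\pi}\partial\db|z|^2$. We shall use only this description. So the proof below applies to every generically immersive holomorphic map $f:\tX\to\sD_{a,b}$ which is equivariant for a representation in $PU(a,b)$.

\subsection{The inequality in Theorem~\ref{thmB}}

Let $x$ be a point where $f$ is immersive. Normalize $f(x)=0$ and put $S=df(T_x\tX)$. The orthogonal projection of $f$ to $S$ is a chart $z$, defined for $|z|<\delta$, in which
$$
f(z)=z+g(z),\qquad g(z)\in S^\perp .
$$
All elements of $S$ have rank at most $r$. Therefore
\begin{equation}\label{trace}
|z|^2=\tr(f(z)z^*)\le\|f(z)\|\,\|z\|_1\le\sqrt r\,|z|\,\|f(z)\| .
\end{equation}
For $\sqrt r\,\varepsilon<\delta$, the set $U_\varepsilon=\{z:|z|<\delta,\ \|f(z)\|<\varepsilon\}$ is thus contained in the ball $|z|<\sqrt r\,\varepsilon$, and $\|f\|=\varepsilon$ on its boundary. Corollary~\ref{bounded} and \eqref{lambda} give
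\begin{equation}\label{pointwise}
\beta_{\tX}(x)\ \ge\ \frac{\varepsilon^{2n}}{\vol(U_\varepsilon)}\,|dz|^2\ \ge\ \frac{|dz|^2}{r^n\vol(\B_n)}\ =\ \frac{\lambda^n(x)}{r^n}.
\end{equation}
We integrate over $X$ and apply Proposition~\ref{index}. \qed

\subsection{The case of equality in Theorem~\ref{thmB}}

Assume that $\int_X\lambda^n=r^n\chi(K_X)$. Then \eqref{pointwise} is an equality at every immersive point and for every small $\varepsilon$. So $U_\varepsilon$ is dense in the ball of radius $\sqrt r\,\varepsilon$. It follows that $\|f(z)\|=|z|/\sqrt r$ for all $|z|<\delta$, and both inequalities in \eqref{trace} are equalities.

Fix $z\ne0$ and put $s=|z|/\sqrt r$. The equality $\|z\|_1=\sqrt r|z|$ says that $z$ has exactly $r$ non--zero singular values, all equal to $s$. Choose orthonormal bases in which $z$ has upper left block $sI_r$ and is zero elsewhere. The matrix $f(z)$ has norm $s$, and its upper left block has trace $rs$. Hence its first $r$ diagonal entries equal $s$, and the other entries in the first $r$ rows and columns vanish. The same applies to $tz$ for $0<|t|\le1$, which has the same kernel and image as $z$. Thus
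$$
f(tz)=\begin{pmatrix} tsI_r&0\\0&d(t)\end{pmatrix},\qquad d(0)=0 .
$$
The derivative in $t$ has rank at most $r$, so $d'=0$ and $d=0$. This proves $g=0$. By analytic continuation $f(\tX)$ lies in $\sD'=S\cap\sD_{a,b}$, which is the Euclidean ball of radius $\sqrt r$ in $S$.

Now $\sD'$ is the only connected closed complex submanifold of dimension $n$ which contains $f(\tX)$. Hence it is invariant under the monodromy, and up to the normalization it does not depend on $x$. Its second fundamental form vanishes at $f(x)=0$, since the isometry $z\mapsto-z$ preserves $\sD'$. As $x$ varies, these points fill an open subset of $\sD'$. By real analyticity $\sD'$ is totally geodesic. By \eqref{lambda} we also have $\lambda^n=r^nf^*\beta_{\sD'}$ at all immersive points. Therefore $\int_Xf^*\beta_{\sD'}=\chi(K_X)$, and Proposition~\ref{holomorphic} provides the required morphism.

Conversely, let $\sD'\subset\sD_{a,b}$ be a totally geodesic copy of $\B_n$. Move any of its points to the origin, so that $\sD'=S\cap\sD_{a,b}$ for a linear subspace $S$. Every $z\in S\setminus\{0\}$ is tangent to a totally geodesic holomorphic disc. This means that $zz^*z\in\C z$, so the non--zero singular values of $z$ are equal. Hence $\rk z=|z|^2/\|z\|^2$. By continuity this rank is the same for all non--zero tangent vectors of $\sD'$, so it equals $r$. Thus $\sD'$ is the ball of radius $\sqrt r$ in $S$, and $\lambda^n=r^nf^*\beta_{\sD'}$. Proposition~\ref{holomorphic} now gives equality. \qed

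\subsection{Subvarieties of ball quotients}

For $a=1$ and $b=m$ the domain is $\B_m$ and $r=1$. The invariant form is the Chern form of the canonical bundle divided by $m+1$.

\begin{proof}[Proof of Theorem~\ref{thmD}]
Lift $X\to Y$ to an equivariant map $f:\tX\to\B_m$. Then $\int_X\lambda^n=K_Y^n\cdot Z/(m+1)^n$. The two preceding subsections give the inequality, and show that in the case of equality $f(\tX)$ is a totally geodesic subball. Conversely, if $Z$ is the image of such a subball, its normalization is a smooth compact quotient of that subball, and equality holds.
\end{proof}

For any representation $\rho:\Gamma\to PU(m,1)$, let $\lambda_\rho\in H^2(X,\R)$ be the class obtained by pulling back the same invariant form with a smooth equivariant map.

\begin{cor}
If $n\ge2$ and $\lambda_\rho^n\ne0$, then $|\lambda_\rho^n|\le\chi(K_X)$. Equality implies that $X$ is bimeromorphic to a smooth compact quotient of $\B_n$.
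\end{cor}

\begin{proof}
The Busemann functions of $\B_m$ are, up to a constant factor, potentials of the invariant form. So $\lambda_\rho$ would vanish if $\rho$ fixed a boundary point. By (a) there is an equivariant harmonic map, and it has real rank $2n>2$ at some point. By (b) it is holomorphic after a conjugation, and the proof of Theorem~\ref{thmB} applies.
\end{proof}

\section{Variations of Hodge structure of higher weight}\label{higher}

Let $\V$ be as in Theorem~\ref{thmC}, so that $w\ge1$. Put $R=\rk\V$ and $c=\cos\frac{\pi}{w+2}$. Fix $x\in\tX$ and choose flat sections $e_1,\dots,e_R$ on $\tX$ which at $x$ form an orthonormal basis adapted to the Hodge decomposition. Using the Hodge norm we define
$$
N=\sum_j|e_j|^2-R .
$$

\subsection{Hodge norms of flat sections}

In this subsection we restrict to a holomorphic disc in $\tX$. We write $\partial$ and $\db$ for the derivatives in its coordinate, and $\theta$ for the Higgs field in that direction.

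\begin{lemma}\label{norms}
One has $N\ge0$, $\partial\db N\ge4|\theta|^2$ and
$$
|\partial N|^2\le\min\{N,\ c(N+R)\}\cdot\partial\db N .
$$
At the point $x$ one has $N=\partial N=\partial^2N=0$ and $\partial\db N=4|\theta|^2$.
\end{lemma}

\begin{proof}
The flat connection is $D+\theta+\theta^*$, where $D$ is the Chern connection of $E$. Since $\theta$ is holomorphic, a flat section $e$ satisfies
\begin{equation}\label{flat}
\partial|e|^2=-2\langle\theta e,e\rangle,\qquad \partial\db|e|^2=2|\theta e|^2+2|\theta^*e|^2 .
\end{equation}
Let $A=\sum_j\langle\cdot,e_j\rangle e_j$, a positive Hermitian endomorphism of $E$. Summing \eqref{flat} gives
$$
N=\tr A-R,\qquad \partial N=-2\tr(\theta A),\qquad \partial\db N=2\tr\bigl((\theta\theta^*+\theta^*\theta)A\bigr).
$$
At $x$ we have $A=1$ and $D^{1,0}A=-2\theta$. The endomorphisms $\theta$, $\theta^2$ and $D^{1,0}\theta$ shift the Hodge degree and so have trace zero. This proves the assertions at $x$.

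Let $J$ act on $E^{p,w-p}$ by $(-1)^p$. At any point we can write $A=\gamma\gamma^*$, where $\gamma$ maps an adapted orthonormal basis to $(e_j)$. As $\gamma$ preserves the polarization $\langle J\cdot,\cdot\rangle$, we get $JAJ=A^{-1}$. Moreover $J\theta J=-\theta$. So we may replace $A$ by $(A+A^{-1})/2$ in the formulas for $N$ and $\partial\db N$, and by $(A-A^{-1})/2$ in the formula for $\partial N$. Take an orthonormal basis in which $A$ is diagonal with entries $\exp(2t_i)$, and put $s_i=\sinh t_i$. Then
\begin{gather*}
N=2\sum_is_i^2,\qquad \partial N=-4\sum_is_i\sqrt{1+s_i^2}\;\theta_{ii},\\
\partial\db N=4|\theta|^2+4\sum_{i,j}(s_i^2+s_j^2)|\theta_{ij}|^2 .
\end{gather*}
This gives the first two inequalities. Rotate the coordinate so that $\partial N$ is real at the point considered. Since $\tr\theta^2=0$, we have
$$
\sum_i({\rm Re}\,\theta_{ii})^2\le\tfrac14|\theta+\theta^*|^2=\tfrac12|\theta|^2 .
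$$
The Cauchy--Schwarz inequality now yields
$$
|\partial N|^2\le8N\sum_i(1+s_i^2)({\rm Re}\,\theta_{ii})^2\le N\Bigl(4|\theta|^2+8\sum_is_i^2|\theta_{ii}|^2\Bigr)\le N\,\partial\db N .
$$

For the other bound, decompose a flat section into its Hodge components, $e=\sum_{p=0}^we^p$. The number $|\langle\theta e^p,e^{p-1}\rangle|$ is bounded by $|\theta e^p||e^{p-1}|$ and by $|e^p||\theta^*e^{p-1}|$, hence by their geometric mean. Therefore
\begin{align*}
|\langle\theta e,e\rangle|^2&\le\sum_p|\theta e^p||\theta^*e^{p-1}|\cdot\sum_p|e^p||e^{p-1}|\\
&\le\tfrac12\bigl(|\theta e|^2+|\theta^*e|^2\bigr)\cdot c\,|e|^2 .
\end{align*}
Here we used that $c$ is the largest eigenvalue of the quadratic form $\sum_{p=1}^wy_py_{p-1}$ on $\R^{w+1}$. By \eqref{flat} this reads $\bigl|\partial|e|^2\bigr|^2\le c\,|e|^2\,\partial\db|e|^2$. Summing over the $e_j$ with Cauchy--Schwarz, we obtain $|\partial N|^2\le c(N+R)\,\partial\db N$.
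\end{proof}

\subsection{The Arakelov inequality in weight $w$}

We prove Theorem~\ref{thmC} with
$$
C_w=\frac{c}{4(1-c)}\exp\Bigl(\frac1{1-c}\Bigr).
$$

\begin{proof}[Proof of Theorem~\ref{thmC}]
By Lemma~\ref{norms}, the function $\psi=\log(N+R)$ satisfies
$$
\partial\db\psi\ge\frac{4(1-c)|\theta|^2}{N+R}
$$
on every disc, and $|\partial\psi|\le2\|\theta\|$ by \eqref{flat}. As $\V$ has maximal variation and $X$ is compact, Proposition~\ref{index} applies.

It remains to bound $\beta_{\tX}$ at a point $x$ where $\xi\mapsto\theta_\xi$ is injective. Let $\mu(t)=\min\{t,c(t+R)\}$. This function has a corner at $t_0=cR/(1-c)$. Let $P>0$ be the solution of $P'=-P/\mu$ on $(0,\infty)$ with $P(t)=1/t$ for small $t$. Then
$$
P(t)=\frac1{t_0}\Bigl(\frac{t_0+R}{t+R}\Bigr)^{1/c}\quad(t\ge t_0),\qquad \int_{t_0}^\infty P=\frac1{1-c}.
$$
Hence $u(t)=-\int_t^\infty P$ is negative, and for small $t$ it equals $\log(t/T)$, where
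$$
T=t_0\exp\Bigl(\frac1{1-c}\Bigr)=4C_wR .
$$
To make $u$ smooth, we enlarge $\mu$ slightly near $t_0$ to a smooth function and repeat the construction. This changes $T$ by an arbitrarily small amount. Where $N>0$, Lemma~\ref{norms} gives
$$
\partial\db\,u(N)=P(N)\Bigl(\partial\db N-\frac{|\partial N|^2}{\mu(N)}\Bigr)\ge0 .
$$
So $v=\exp u(N)$ is a smooth function with values in $[0,1]$, it equals $N/T$ near the zeros of $N$, and $\log v$ is plurisubharmonic on $\tX$.

Choose a chart at $x$ as in \eqref{lambda}. By the last part of Lemma~\ref{norms},
$$
v=\frac4T|z|^2+O(|z|^3).
$$
Apply Lemma~\ref{bergman} with $k=1$ to a coordinate ball and let its radius tend to zero. We obtain
$$
\beta_{\tX}(x)\ge\Bigl(\frac4T\Bigr)^n\frac{|dz|^2}{\vol(\B_n)}=\Bigl(\frac4T\Bigr)^n\lambda^n(x).
$$
Letting $T$ tend to $4C_wR$ and integrating over $X$ completes the proof.
\end{proof}

\end{document}
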